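\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\SL}{\mathbf{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}
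\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Hilbert Irreducibility on Kuga-Sato Varieties]{Hilbert Irreducibility for Special Points on Kuga-Sato Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A CM elliptic curve together with $r$ torsion points is a special point of the Kuga-Sato variety $W^r$. Its preimages in every congruence cover of $W^r$ are defined over the maximal abelian extension of the CM field. We prove that in all other covers the opposite happens. If a finite cover of $W^r$, possibly ramified, has no congruence subcover, then its fibre over each special point outside a proper closed subset is irreducible over that abelian extension. The CM field, the conductor and the torsion points vary without restriction.

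It follows that equidistribution of genus orbits lifts from $W^r$ to such covers, which are in general not homogeneous spaces. We also deduce an open image theorem for $\ell$-adic local systems at special points, and cases of the Zilber-Pink conjecture. The proof uses the recently obtained zero-free half-plane for Hecke $L$-functions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The main theorem can be read as a statement about Galois orbits in finite covers, or as a statement about $\ell$-adic representations. We begin with the first reading.

\subsection{Galois Orbits of Special Points in Covers}
\subsubsection{Kuga-Sato Varieties}
Fix $r\geq 0$ and a connected modular curve $Y$ that is a fine moduli space, such as $Y_1(N)$ with $N\geq4$ or $Y(N)$ with $N\geq 3$. The Kuga-Sato variety $W=W^r$ is the $r$-th fibre power of the universal elliptic curve over $Y$. A point $x=(E,\mathfrak{l};P_1,\dots,P_r)$ of $W$ is \emph{special} if $E$ has complex multiplication and the $P_i$ are torsion points. We write $K$ for the CM field of $x$ and $D$ for the discriminant of $\End(E)$.

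Class field theory identifies the Galois orbits of special points with orbits of ad\`elic tori. Starting from this, Khayutin \cite{Kh} proved that the $\Gal(\Qbar/\Q^{\ab})$-orbits, called \emph{genus orbits}, of a strict sequence of special points equidistribute in $W(\C)$, under congruence conditions at two primes.

A general family of elliptic curves with marked points is parameterized by a ramified cover of $W$. On such a cover there is neither a reciprocity law nor a group action. This paper determines the Galois orbits there.

\subsubsection{Congruence Covers}
Let $W(n)$ be the $r$-th Kuga-Sato variety over $Y(n)$. When $n$ is divisible by the level of $Y$, forgetting level structure and multiplying each $P_i$ by $n$ defines a finite \'etale map $W(n)\to W$. These maps are the \emph{congruence covers}. The special points of $W(n)$ are defined over $K^{\ab}$, so the fibres of a congruence cover over special points split completely over $K^{\ab}$.

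\begin{defi}
A \emph{cover} of $W$ is a finite surjective morphism $\pi\colon V\to W$ over a number field, with $V$ geometrically irreducible. It has \emph{no congruence subcover} if $V\times_W W(n)$ is geometrically irreducible for every $n$.
\end{defi}

After pull-back to a suitable $W(n)$, each component of an arbitrary cover has this property.

\subsubsection{Irreducibility}
\begin{thm}\label{thm:main}
Let $\pi\colon V\to W^r$ be a cover defined over a number field $k$, with no congruence subcover. There is a proper Zariski closed subset $Z\subset W^r$ such that, for every special point $x\notin Z$, the fibre $\pi^{-1}(x)$ is a single orbit of $\Gal(\Qbar/(kK)^{\ab})$.
\end{thm}

Here $(kK)^{\ab}$ is the maximal abelian extension of the compositum $kK$. No relation is assumed between $D$ and the orders of the $P_i$, and there is no congruence condition. By the Andr\'e-Oort conjecture for $W^r$ \cite{Ha}, a sequence that is strict in the sense of \cite{Kh} eventually leaves $Z$.

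The theorem contains a converse to Kronecker's Jugendtraum in several variables. Let $\cF=\bigcup_n\Qbar(W(n))$ be the field of elliptic modular functions of all levels.

\begin{cor}\label{cor:converse}
Let $f\in k(W^r)[T]$ be non-constant. If $f(x,T)$ has a root in $(kK)^{\ab}$ for a Zariski dense set of special points $x$, then $f$ has a root in $\cF$.
\end{cor}

\subsubsection{Equidistribution}
Denote by $m$ the uniform probability measure on $W(\C)$.

\begin{cor}\label{cor:equi}
Let $\pi\colon V\to W^r$ be a cover defined over $\Q^{\ab}$, with no congruence subcover. Let $\{x_i\}$ be special points whose genus orbits equidistribute with respect to $m$, and choose any $v_i\in\pi^{-1}(x_i)$. Then the genus orbits of the $v_i$ equidistribute in $V(\C)$ with respect to $\pi^*m/\deg\pi$.
\end{cor}

Thus the main theorem of \cite{Kh} holds in every such cover. The corollary inherits whatever hypotheses are used to prove equidistribution in $W^r$, and we do not weaken those.

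\subsubsection{Earlier Work}
The model for Theorem \ref{thm:main} is the cyclotomic irreducibility theorem of Dvornicich and Zannier \cite{DZ}, which concerns torsion points of a fixed torus. Zannier \cite{Za} took up the question for other fixed algebraic groups, and our hypothesis is the analogue of his pull-back condition. Special points of $W^r$ differ from torsion points of a fixed group in two respects: their heights are unbounded, and the abelian field varies with the point.

On the modular side, Ihara \cite{Ih} proved that the supersingular points of a modular curve over $\F_{p^2}$ cannot all split in a non-trivial unramified cover. Cornut \cite{Co}, following Vatsal \cite{Va}, combined this with the surjectivity of supersingular reduction to study Heegner points in an anticyclotomic tower. That argument is the origin of \S\ref{sec:ss}. Ihara's theorem itself does not reach ramified covers, and in general it gives no irreducibility for covers that are not Galois.

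\subsubsection{Methods}
We may assume that the cover is Galois with group $G$. The task is to realize enough conjugacy classes of $G$ as Frobenius elements above a given special point. There are three steps.

\paragraph{Transfer} If $p$ is a small prime inert in $K$, the conjugates of a CM point reduce onto all supersingular points. This is a form of a theorem of Michel \cite{Mi}. So a Frobenius element above \emph{one} CM point, the seed, reappears above every CM point of large discriminant, provided that the torsion order is small.

\paragraph{Seeds} We build seeds whose fibre is independent of the fibre over a complex conjugate point. This lets us prescribe the square of a Frobenius element at an inert prime. For covers of $Y$, the seeds are canonical lifts. Their construction rests on the independence of Hecke translates of a non-congruence cover, a phenomenon also exploited in \cite{CDT}. For covers that ramify along the fibres of $W\to Y$, the seeds are torsion points on one fixed CM curve.

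\paragraph{Reduction of the Torsion Order} Transfer fails when the torsion order exceeds a small power of $|D|$. We show that an exceptional point can then be replaced by another one, on the same elliptic curve, of order $|D|^{o(1)}$. This needs an irreducibility theorem on $E^r$ whose exceptional set is polynomially bounded in the height of $E$, uniformly over all CM curves (Theorem \ref{thm:fibre}). We prove it with an interpolation determinant. The Frobenius congruence enters as in \cite{Do,AD}, and the large power of $p$ that we extract is an explicit substitute for the variational argument of \cite{Yu}.

\subsection{Galois Representations at Special Points}
Let $V$ be a smooth geometrically irreducible variety over a number field, with a dominant quasi-finite morphism to $W^r$. Call a point of $V$ special if its image is special.

\begin{thm}\label{thm:open}
Let $\rho\colon\pi_1(V)\to\mathbf{GL}_n(\Z_\ell)$ be continuous, and let $\Pi=\rho(\pi_1(V_{\Qbar}))$. Assume that the Lie algebra of $\Pi$ has no quotient isomorphic to $\mathfrak{sl}_2(\Q_\ell)$. Then there is an open subgroup of $\Pi$ that is contained in the image of the Galois representation $\rho_v$ for all special points $v$ outside a proper closed subset of $V$.
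\end{thm}

Some hypothesis is needed to exclude the Tate module of $E$ itself. The theorem is a counterpart, for special points, of the result of Cadoret and Tamagawa \cite{CT} on points of bounded degree on curves. It gives the following statements on unlikely intersections.

\begin{cor}\label{cor:ZP}
\hfill
\begin{enumerate}
\item Let $\mathcal{X}\to V$ be a smooth projective family whose monodromy on $H^2$ satisfies the hypothesis of Theorem \ref{thm:open}. The special points $v$ at which the Picard number of $\mathcal{X}_v$ exceeds its generic value are not Zariski dense.
\item Let $S$ be a connected Shimura variety whose adjoint group has no factor of type $A_1$. Let $V\subset W^r\times S$ be irreducible, defined over $\Qbar$, dominant and generically finite over $W^r$, and with Hodge generic image in $S$. The points $(x,s)\in V$ with $x$ special and $s$ on a proper special subvariety of $S$ are not Zariski dense in $V$.
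\end{enumerate}
\end{cor}

Part (2) is a case of the Zilber-Pink conjecture. It allows Shimura varieties of exceptional type and needs no isogeny estimate.

\subsection{Further Discussion}
Our proofs depend on the zero-free half-plane for Hecke $L$-functions over arbitrary number fields. This was obtained in the 2026 preprints \cite{CuTh,Liu}, which build on \cite{OAI}. It is quoted as Theorem \ref{thm:QRH} and is used only to find small primes in Lemma \ref{lem:primes}. We do not treat Shimura varieties whose pure part has dimension greater than one.

\subsection{Organization of the Paper}\hfill\\
In \S\ref{sec:prelim} we reduce to Galois covers and collect the facts that we quote.\\
In \S\ref{sec:ss} we prove the transfer principle.\\
In \S\ref{sec:curve} we treat covers that come from the base curve.\\
In \S\ref{sec:fibre} we prove the uniform theorem on a single fibre.\\
In \S\ref{sec:proof} we combine these to prove Theorem \ref{thm:main}.\\
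In \S\ref{sec:app} we deduce the remaining statements.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
\begin{enumerate}
\item We fix $\Qbar\subset\C$ and write $G_F=\Gal(\Qbar/F)$. The standard complex conjugation is $c$. By \emph{a} complex conjugation we mean any conjugate of $c$ in $G_\Q$.
\item For $n\geq3$, the curve $Y(n)$ over $\Q(\zeta_n)$ classifies triples $(E,e_1,e_2)$, where $e_1,e_2$ is a basis of $E[n]$ with Weil pairing $\zeta_n$.
\item The absolute logarithmic Weil height is $h$.
\item When $k$ and a CM field $K$ are given, $\K=(kK)^{\ab}$.
\item The letter $C$ denotes a constant that may change from line to line.
\end{enumerate}

\subsection{Complex Multiplication}
Let $\tau\in Y(N)$ correspond to a curve $E$ with CM by the order $\cO\subset K$ of discriminant $D$. Since $Y(N)$ is a fine moduli space, $E$ has a preferred model over $K(\tau)$. Let $\hat\cO^\times(N)$ be the group of $u\in\hat\cO^\times$ with $u\equiv1\bmod N$.

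By the main theorem of complex multiplication \cite[Theorem 5.4]{Sh}, $G_K$ acts on $\tau$ through the Artin map to
\[
A=K^\times\backslash\hat K^\times/\hat\cO^\times(N).
\]
With a suitable normalization, an id\`ele $t$ replaces the Tate module of $E$ and the level structure by their images under $t$. We use three consequences.
\begin{enumerate}[label=(CM\arabic*)]
\item The extension $K(\tau)/K$ is abelian and unramified outside $ND$.
\item The group $G_{K(\tau)}$ acts on $E_{\mathrm{tors}}$ through the whole of $\hat\cO^\times(N)$.
\item Let $p\nmid D$ be inert in $K$, with $p\equiv-1\bmod N$. Then $p\cO_K$ splits completely in $K(\tau)$, and its Frobenius acts as $-p$ on the prime-to-$p$ torsion of $E$.
\end{enumerate}
For (CM3), note that $p\cO_K$ has the generator $-p\equiv1\bmod N$. The Frobenius endomorphism of the reduction is an element of $\cO$ of norm $p^2$ that is $1$ modulo $N$, so it equals $-p$.

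We also use two height bounds. First, $h(j(E))\ll_\varepsilon|D|^\varepsilon$, see \cite[\S4]{HP}. Second, the coordinates of a torsion point on $\upsilon^2=\xi^3+a_4\xi+a_6$ have height $\ll1+h(a_4)+h(a_6)$, see \cite{Zi}.

\subsection{Torsors}\label{sec:torsors}
Let $k$ be a Galois number field containing $\zeta_{N_0}$, where $N_0\geq 3$. Let $U$ be a dense open subset of $W(N_0)_k$, and let $V\to U$ be a right torsor under a finite group $G$. We call the torsor \emph{admissible} if it remains geometrically connected after pull-back to every congruence cover.

For $x\in U(H)$ with $H\supset k$, choose $v\in V$ above $x$ and define $\rho_x\colon G_H\to G$ by $\sigma v=v\rho_x(\sigma)$. This homomorphism is well defined up to conjugation.

We spread the torsor out to $\mathcal{V}\to\mathcal{U}$ over $\cO_k[1/m_0]$, where $N_0\mid m_0$ and $\mathcal{U}$ is open in the standard model of $W(N_0)$. A point $s\in\mathcal{U}(\F_q)$ then has a Frobenius class $\Fr(s)\subset G$.

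\begin{thm}\label{thm:galois}
If $V\to U$ is admissible, then $\rho_x(G_\K)=G$ for all special points $x$ outside a proper closed subset of $U$.
\end{thm}

This implies Theorem \ref{thm:main}. Let $M$ be the Galois closure of $k(V)/k(W)$, and put $G=\Gal(M\cF/\cF)$. The hypothesis of Theorem \ref{thm:main} says that $G$ permutes the sheets of $V$ transitively. For $N_0$ and $k$ large enough, $M\cdot k(W(N_0))$ is the function field of an admissible $G$-torsor. Special points of $W$ lift to special points of $W(N_0)$ with the same CM field, and the claim follows.

In the same way we may always raise the level, enlarge $k$ and shrink $U$.

\subsection{Small Primes}
\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2]{CuTh}, \cite{Liu}}]\label{thm:QRH}
Finite-order Hecke $L$-functions of number fields have no zeros with $\Re s>31/32$.
\end{thm}

\begin{lem}\label{lem:primes}
There is an absolute constant $C$ with the following property. Let $\phi$ be an automorphism of a number field $L$, and let $z\geq2+[L:\Q]+\log|\disc L|$. Then there are at least $z$ primes $p\leq z^C$, unramified in $L$, that lie below a prime $\fP$ with $\phi(a)\equiv a^p\bmod\fP$ for all $a\in\cO_L$.
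\end{lem}
\begin{proof}
Apply the explicit formula to the characters of the cyclic extension $L/L^\phi$. The argument of \cite[Theorem 5.15]{IK}, with $31/32$ in place of $1/2$, gives
\[
\sum_{\Nr\fp\leq y,\ \mathrm{Frob}_\fp=\phi}\log\Nr\fp=\frac{y}{\ord\phi}+O\bigl(zy^{31/32}\log^2y\bigr),
\]
where $\fp$ runs over the primes of $L^\phi$. Primes of degree greater than one, and primes above divisors of $\disc L$, contribute $O(z^2y^{1/2}\log y)$. At most $z$ primes $\fp$ lie above each rational prime. Now take $y=z^C$.
\end{proof}

\section{Supersingular Reduction}\label{sec:ss}
\subsection{Surjectivity}
The next proposition is a variant of a theorem of Michel \cite{Mi}. We need it for arbitrary orders and with uniformity in the level, so we include a proof. The local estimate is of the kind used in \cite{CU}.

\begin{prop}\label{prop:surj}
There is an absolute constant $\delta>0$ such that the following holds for all large $|D|$. Let $\tau\in Y(N)$ be a CM point of discriminant $D$. Let $p\nmid ND$ be inert in $K$, let $\fP\mid p$ be a place of $\Qbar$, and let $F\supset K(\zeta_N)$ be a number field. Assume that $p$, $N$ and $[F:K(\zeta_N)]$ are at most $|D|^\delta$. Then every supersingular point of $Y(N)$ modulo $\fP$ is the reduction of a point of $G_F\tau$.
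\end{prop}
\begin{proof}
\emph{The double quotient.} The reduction $\bar E$ of $E$ is supersingular. The ring $R=\End\bar E$ is a maximal order in the quaternion algebra $B\supset K$ ramified at $p$ and $\infty$, and $R_v\cap K_v=\cO_v$ for every prime $v$. Let $\mathcal{K}<\hat R^\times$ be the principal congruence subgroup of level $N$.

Every supersingular curve is related to $\bar E$ by an isogeny of degree prime to $p$. Hence supersingular curves with a basis of their $N$-torsion are parameterized by
\[
\mathcal{S}=B^\times\backslash\hat B^\times/\mathcal{K},\qquad|\mathcal{S}|\leq pN^4.
\]
The Weil pairing is given by the reduced norm $\mathcal{S}\to(\Z/N)^\times$. The supersingular points of $Y(N)$ form the fibre $\mathcal{S}^0$ over $1$.

Every class in $A$ has a representative that is trivial at $p$, and reduction commutes with isogenies of degree prime to $p$. So reduction of the conjugates of $\tau$ is the natural map $A\to\mathcal{S}$. The image $A'$ of $G_F$ in $A$ has index at most $|D|^{2\delta}$ and maps into $\mathcal{S}^0$.

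\emph{Spectral expansion.} As $N\geq3$, the Haar probability measure induces the uniform measure on $\mathcal{S}$. The space $L^2(\mathcal{S})$ has an orthonormal basis consisting of characters of the reduced norm and of pure tensors $\psi$ in infinite-dimensional automorphic representations $\pi$. Each such $\pi$ corresponds to a holomorphic newform of weight $2$ and level dividing $pN^2$, so it is tempered. For $\chi\in\hat A$ put
\[
P_\chi(\psi)=\frac{1}{|A|}\sum_{t\in A}\psi(t)\chi(t).
\]
Expand the indicator function of a point $s\in\mathcal{S}^0$ in this basis. The characters are trivial on $\mathcal{S}^0$, and $\sum_\psi|\psi(s)|\leq|\mathcal{S}|$ by Cauchy-Schwarz. Therefore
\begin{equation}\label{eq:count}
\frac{|\mathcal{S}|}{|A'|}\,\#\{t\in A' : t\mapsto s\}\geq1-|\mathcal{S}|\,[A:A']\max_{\psi,\chi}|P_\chi(\psi)|.
\end{equation}

\emph{Periods.} Write $D=D_Km^2$, with $D_K$ fundamental. The period vanishes unless $\chi$ is compatible with the central character of $\pi$. In that case Waldspurger's formula \cite[Theorem 1.4]{YZZ} gives
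\[
|P_\chi(\psi)|^2\ll\frac{L(1/2,\pi\times\theta_\chi)}{|D_K|^{1/2}L(1,\chi_K)^2L(1,\pi,\Ad)}\prod_{v\mid pND}CI_v,\qquad
I_v=\int_{K_v^\times/\Q_v^\times}|\langle\pi_v(t)\psi_v,\psi_v\rangle|\,dt.
\]
Here $\|\psi_v\|=1$, the image of $\cO_{K_v}^\times$ has volume one, and $C$ is absolute because $\pi_v$ is tempered.

Clearly $I_p\leq1$. For $v\neq p$, let $o$ be the vertex of the Bruhat-Tits tree fixed by $R_v^\times$, and let $d(t)$ be the distance from $o$ to $to$. By \cite{CHH}, the integrand is at most
\[
|\mathbf{GL}_2(\Z_v/N)|\,(1+d(t))\,v^{-d(t)/2}.
\]
Put $e=\ord_v m$. The vertex $o$ is at distance $e$ from the subtree of lattices stable under $\cO_{K_v}$. Let $o'$ be the nearest vertex of that subtree. There are two cases.
\begin{itemize}
\item If $t$ moves $o'$ by a distance $i>0$, then $d(t)=2e+i$. For each $i$, these $t$ have measure at most $2$.
\item If $t$ fixes $o'$, then $d(t)=2(e-i)$, where $i\leq e$ is maximal with $t\in\Q_v^\times(\Z_v+v^i\cO_{K_v})^\times$. This subgroup has measure at most $2v^{-i}$.
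\end{itemize}
Summing over $i$ gives $I_v\ll|\mathbf{GL}_2(\Z_v/N)|(e+1)^2v^{-e}$.

The theta series $\theta_\chi$ has conductor at most $N^2|D|$. The subconvex bound of Michel and Venkatesh \cite[Theorem 1.2]{MV} is polynomial in the conductor of the second representation. It gives
\[
L(1/2,\pi\times\theta_\chi)\ll(pN)^C|D|^{1/2-2\delta_0}
\]
with an absolute $\delta_0>0$. Together with Siegel's bound for $L(1,\chi_K)$ and the bound of \cite{HL} for $L(1,\pi,\Ad)$, we obtain $|P_\chi(\psi)|^2\ll(pN)^C|D|^{-\delta_0}$. So the right side of \eqref{eq:count} is positive when $\delta$ is small and $|D|$ is large.
\end{proof}

\subsection{The Transfer Principle}
Fix a torsor as in \S\ref{sec:torsors}, and let $N_0\mid N$. A \emph{torsion curve} is a map $\iota\colon Y(N)\to W(N_0)$ that lowers the level and sets $P_i=a_ie_1+b_ie_2$, for fixed $a_i,b_i\in\Z/N$. It is defined over $\Z[\zeta_N,1/N]$. Every special point is $x=\iota(\tilde x)$ for some torsion curve and some CM point $\tilde x\in Y(N)$.

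\begin{defi}
An element $g\in G$ is \emph{witnessed} for $(\iota,\tilde x)$ if there is a place $\fP$ of $\Qbar$, above a prime $p\leq|D|^\delta$ not dividing $m_0ND$, such that:
\begin{enumerate}
\item $\fP$ is unramified in $kK(\zeta_N)$, and its Frobenius acts on this field as a complex conjugation;
\item there are supersingular points $s_1,s_g\in Y(N)(\F_{p^2})$ whose images under $\iota$ lie in $\mathcal{U}$ and have Frobenius classes containing $1$ and $g$ respectively.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:transfer}
Let $x=\iota(\tilde x)\in U$, with $|D|$ large in terms of $k$ and with $N\leq|D|^\delta$. Let $G_1$ be a normal subgroup of $G$. Assume that $\rho_x(G_\K)G_1=G$ and that every $g\in G_1$ is witnessed. Then $\rho_x(G_\K)=G$.
\end{prop}
\begin{proof}
Put $H=kK(\tilde x)\subset\K$, and define $\rho_x$ using a point $v$ above $x$. Fix $g\in G_1$ and a place $\fP$ that witnesses it. Let $\Phi$ be an element of the decomposition group of $\fP$ that induces $a\mapsto a^{p^2}$. By (1), $p$ is inert in $K$ and $p\equiv-1\bmod N$. So $\Phi\in G_H$ by (CM3).

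By Proposition \ref{prop:surj}, there are $\nu_1,\nu_g\in G_{kK(\zeta_N)}$ such that $\nu_1\tilde x$ and $\nu_g\tilde x$ reduce to $s_1$ and $s_g$. For $\nu=\nu_1$ or $\nu_g$ we have
\[
\nu^{-1}\Phi\nu\in G_H,\qquad\Phi(\nu v)=(\nu v)\,\rho_x(\nu^{-1}\Phi\nu).
\]
Reduction is injective on the fibres of $\mathcal{V}\to\mathcal{U}$. It follows that
\begin{equation}\label{eq:two}
\rho_x(\nu_1^{-1}\Phi\nu_1)=1,\qquad\rho_x(\nu_g^{-1}\Phi\nu_g)\text{ is conjugate to }g.
\end{equation}

Let $G'=\rho_x(G_H)$. By \eqref{eq:two}, the $G$-conjugates of $G'\cap G_1$ cover $G_1$. Since $G=G'G_1$ and $G'$ normalizes $G'\cap G_1$, they are all $G_1$-conjugates. A finite group is not a union of conjugates of a proper subgroup. Hence $G'\supset G_1$, and $G'=G$.

Now $\rho_x(G_\K)$ is normal in $G$, with abelian quotient. Let $\lambda$ be a character of this quotient. Then $\lambda\circ\rho_x$ factors through $\Gal(\K/H)$, on which $G_{kK}$ acts trivially by conjugation. So \eqref{eq:two} gives $\lambda(g)=1$ for all $g\in G_1$. As $\rho_x(G_\K)G_1=G$, we conclude that $\lambda=1$.
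\end{proof}

\section{Covers of the Modular Curve}\label{sec:curve}
In this section $r=0$, so $\cF$ is the field of modular functions of all levels. The field $\Q(\zeta_N)(Y(N))$ is Galois over $\Q(j)$ \cite[Theorem 6.6]{Sh}. After passing to a Galois closure, raising the level and enlarging $k$, we may therefore assume that the function field $M$ of the admissible torsor $V\to U$ is Galois over $\Q(j)$. We take $U$ to be the preimage of an open subset of the $j$-line over $\Q$, above which $M$ is unramified.

All points of $V$ above a value $a$ of $j$ then generate the same field $M(a)\supset k$, and
\begin{equation}\label{eq:equivariance}
\sigma M(a)=M(\sigma a)\qquad(\sigma\in G_\Q).
\end{equation}

\subsection{Independence of Hecke Translates}
The group $\mathbf{GL}_2^+(\Q)$ acts on $\cF$ by substitution. It therefore acts, by $R\mapsto R^\alpha$, on the set of finite Galois extensions of $\cF$ in a fixed algebraic closure. We use two facts about $\SL_2(\Q)$.
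\begin{itemize}
\item It is perfect and has no proper subgroup of finite index.
\item A topological central extension of $\SL_2(\mathbb{A}_f)$ by $\R/\Z$ that splits over $\SL_2(\Q)$ splits continuously. This is the triviality of the metaplectic kernel \cite{Mo,PR}.
\end{itemize}

\begin{lem}\label{lem:invariant}
If a finite Galois extension $R/\cF$ is fixed by $\SL_2(\Q)$, then $R=\cF$.
\end{lem}
\begin{proof}
Write $R=R_0\cF$, where $R_0$ is a Galois extension of some $\Qbar(Y(n))$ of degree $[R:\cF]$. Consider the points of the upper half-plane $\mathbb{H}$ whose valuation on $\cF$ ramifies in $R$. They form a discrete set that is invariant under $\SL_2(\Q)$, so there are none.

Thus $R_0$ is the function field of $\Gamma_1\backslash\mathbb{H}$, for a normal subgroup $\Gamma_1$ of finite index in $\Gamma(n)$. So $R$ is a field of meromorphic functions on $\mathbb{H}$, and it is stable under substitution by $\SL_2(\Q)$.

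For $\alpha\in\SL_2(\Q)$, the field $R_0\circ\alpha$ lies in $R_0\Qbar(Y(n'))$ for some $n'$. Hence $\Gamma_1$ contains the $\alpha$-conjugate of $\Gamma_1\cap\Gamma(n')$ for suitable $n'$. The groups $\Gamma_1\cap\Gamma(n')$ therefore define a group topology on $\SL_2(\Q)$. Its completion $\tilde{\mathcal{G}}$ is an extension of $\SL_2(\mathbb{A}_f)$ by a finite group $Q$ of order $[R:\cF]$.

The dense subgroup $\SL_2(\Q)$ has no non-trivial finite quotient, so it centralizes $Q$, and $Q$ is central. By the second fact above, every character of $Q$ extends to a continuous character of $\tilde{\mathcal{G}}$. Such a character is trivial, because $\SL_2(\Q)$ is perfect and dense. So $Q=1$.
\end{proof}

\begin{lem}\label{lem:independent}
Put $M_1=M\cF$. There is an integer $m\geq1$ such that $M_1^\alpha$ and $M_1^{\alpha^{-1}}$ are linearly disjoint over $\cF$, where $\alpha=\diag(m,1)$.
\end{lem}
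\begin{proof}
Suppose that $M_1\cap M_1^\beta\neq\cF$ for every $\beta\in\SL_2(\Q)$. Then every $\beta$ maps one of the finitely many non-trivial Galois subextensions of $M_1$ to another. So $\SL_2(\Q)$ is a finite union of cosets of their stabilizers. By B.~H.~Neumann's lemma, one of the stabilizers has finite index, and hence is the whole group. This contradicts Lemma \ref{lem:invariant}.

So $M_1\cap M_1^\beta=\cF$ for some $\beta$. The group $\SL_2(\Z)$ fixes $M_1$, because $M$ is normal over $\Q(j)$. By the theory of elementary divisors we may take $\beta=\diag(m,m^{-1})$, which acts on $\cF$ as $\alpha^2$. Now translate by $\alpha^{-1}$.
\end{proof}

\subsection{Seeds}
\begin{prop}\label{prop:seed}
For every $g\in G$ there are a CM point $x_0\in U$, with CM field $K_0$, and an element $\phi\in G_\Q$ with the following properties. On $kK_0$, the element $\phi$ agrees with a complex conjugation. Its square fixes $x_0$, and $\rho_{x_0}(\phi^2)$ is conjugate to $g$.
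\end{prop}
\begin{proof}
\emph{An ordinary point.} Take $m$ from Lemma \ref{lem:independent}. Put $n=2N_0m$ and $k'=k(\zeta_{n^2})$. The maps $\tau\mapsto m^{\pm1}\tau$ induce morphisms $\alpha_\pm\colon Y(n)\to Y(N_0)$ over $k'$. On the underlying elliptic curves they are the quotients by $\langle(n/m)e_2\rangle$ and by $\langle(n/m)e_1\rangle$.

By Lemma \ref{lem:independent}, the fibre product of $\alpha_+^*V$, $\alpha_-^*V$ and $Y(n^2)$ is a geometrically connected torsor over an open subset of $Y(n)$. Its group is $G\times G\times\Gamma(n)/\Gamma(n^2)$. Reduce it modulo a large unramified prime of $k'$, where it remains geometrically connected. Put $\gamma=\diag(1+n,1-n)$ modulo $n^2$.

By Chebotarev's theorem for curves over finite fields, every large extension $\F_q$ of the residue field has $\gg q$ points with Frobenius class $(g,1,\gamma)$. Only boundedly many of them are supersingular. Choose an ordinary one, $z=(E,e_1,e_2)$.

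The Frobenius endomorphism $\pi$ of $E$ acts on $E[n^2]$ as $\gamma^{\pm1}$. So one of $\pm(\pi-1)/n$ is an endomorphism $\beta_0$ acting on $E[n]$ as $\diag(1,-1)$. Then $\beta=(\beta_0+1)/2$ is an endomorphism acting on $E[m]$ as $\diag(1,0)$. In particular $\Tr\beta\equiv1$ and $\Nr\beta\equiv0$ modulo $m$. Hence the ideal $\mathfrak{m}=(m,\beta)$ of $\End E$ satisfies $\mathfrak{m}\bar{\mathfrak{m}}=(m)$, and
\[
E[\mathfrak{m}]=\langle(n/m)e_2\rangle,\qquad E[\bar{\mathfrak{m}}]=\langle(n/m)e_1\rangle.
\]

\emph{The canonical lift.} Let $\tilde z$ be the canonical lift of $z$ to the Witt vectors of $\F_q$. It is a CM point with the same endomorphism ring. Let $K_0$ be its CM field and $b$ its $j$-invariant. Put $x_\pm=\alpha_\pm(\tilde z)$ and $a_\pm=j(x_\pm)$.

A lift of the $q$-Frobenius restricts to an element $\varrho\in G_{kK_0}$ that fixes $x_\pm$. By the choice of $z$, the element $\rho_{x_+}(\varrho)$ is conjugate to $g$, and $\varrho$ is trivial on $M(a_-)$.

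We have $a_\pm=\sigma^{\pm1}b$, where $\sigma$ is the automorphism of the ring class field attached to $\mathfrak{m}$. The number $b$ has a real conjugate, so it is fixed by some complex conjugation $c_0$. As $c_0$ inverts the ring class group, it exchanges $a_+$ and $a_-$. By \eqref{eq:equivariance}, $c_0\varrho c_0$ is trivial on $M(a_+)$.

Take $x_0=x_+$ and $\phi=\varrho c_0$. Then $\phi$ agrees with $c_0$ on $kK_0$, and $\phi^2=\varrho\cdot c_0\varrho c_0$ agrees with $\varrho$ on $M(a_+)$.
\end{proof}

\subsection{Irreducibility on the Base}
\begin{prop}\label{prop:curve}
Theorem \ref{thm:galois} holds for $r=0$.
\end{prop}
\begin{proof}
Choose a CM point $x_1\in U$, and enlarge $k$ to contain its CM field and the coordinates of its fibre in $V$. Fix $g\in G$ and take $(x_0,\phi)$ from Proposition \ref{prop:seed}. Let $L$ be a Galois number field containing $K_0$ and $M(j(x_0))$.

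Suppose that $\fP$ lies above a large prime $p$ and has Frobenius $\phi$ on $L$. Then $p$ is inert in the CM fields of both $x_1$ and $x_0$. These points therefore reduce to supersingular points of $\mathcal{U}(\F_{p^2})$, with Frobenius classes $1$ and $g$.

Repeat the construction with $L$ in place of $k$ to obtain a second pair $(L',\phi')$. Now let $x$ be a CM point of large discriminant. If $K\not\subset L$, extend $\phi|_L$ to $LK$ so that it is non-trivial on $K$. If $K\subset L$, use $\phi'$ on $L'$.

In both cases we have an automorphism that acts on $kK$ as a complex conjugation. The field on which it acts has bounded degree and logarithmic discriminant $O(\log|D|)$. Lemma \ref{lem:primes} gives a prime $p\leq(\log|D|)^C$ with this Frobenius that avoids the divisors of $D$ and any fixed finite set. So $g$ is witnessed for $x$, with $\iota$ the identity. Apply Proposition \ref{prop:transfer} with $G_1=G$.
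\end{proof}

\section{Torsion Points on a Single Fibre}\label{sec:fibre}
\subsection{Standing Assumptions}
Fix $k$ and $N_0$ as before, and integers $r,d\geq1$. Constants in this section depend only on these data.

Let $\tau\in Y(N_0)$ be a CM point, with curve $E$ and order $\cO$. Put $H=kK(\tau)$, and choose an equation $\upsilon^2=\xi^3+a_4\xi+a_6$ for $E$ over $H$. Let
\[
f\in H[\xi_1,\upsilon_1,\dots,\xi_r,\upsilon_r][T]
\]
be monic in $T$ and of total degree at most $d$. Let $U_f\subset(E\setminus0)^r$ be the set where its discriminant does not vanish. Let $\eta\geq3$ be an upper bound for $\log|D|$ and for the heights of $a_4$, $a_6$ and the coefficients of $f$.

\begin{defi}
\hfill
\begin{enumerate}
\item A \emph{relation of size $\leq\Delta$} for $u\in E^s$ is an equation $\sum\alpha_iu_i=0$, with $\alpha_i\in\cO$ not all zero and $\Nr\alpha_i\leq\Delta$.
\item A \emph{coset map of size $\leq\Delta$} is a map $\varphi\colon E^s\to E^r$ of the form $\varphi(u)=Q+Mu$. Here $Q$ is a torsion point of order at most $\Delta$, and $M$ is a matrix over $\cO$ of rank $s$ whose entries have norm at most $\Delta$. We always take $\Delta$ to be an integer that is at least $2$.
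\item A coset map is \emph{soluble} if its image meets $U_f$ and $f(\varphi(u),T)$ has a root in the function field $\K(E^s)$.
\end{enumerate}
\end{defi}

If $\varphi$ is soluble, then $f(P,T)$ has a root in $\K$ for every torsion point $P\in\varphi(E^s)\cap U_f$. The theorem of this section is a uniform converse.

\begin{thm}\label{thm:fibre}
Let $P\in U_f$ be a torsion point such that $f(P,T)$ has a root in $\K$. Then $P$ lies in the image of a soluble coset map of size at most $\eta^C$.
\end{thm}

We measure degrees on $E^s$ with respect to $\cL=\sum_i\{u_i=0\}$. Pull-back by $[n]$ multiplies the degree of a divisor by $n^2$. If $Z$ is an effective divisor, then $C(\deg Z)\cL-Z$ is ample.

\subsection{Two Counting Lemmas}
\begin{lem}\label{lem:zero}
Let $u\in E^s$ be a torsion point of order dividing $N\geq3$. Suppose that $u$ lies on an effective divisor $Z$, defined over $K(\tau)$, of degree at most $\Delta$. Then $u$ satisfies a relation of size at most $(2\Delta\log N)^C$.
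\end{lem}
\begin{proof}
By (CM2), $Z$ contains $nu$ for every $n\equiv1\bmod N_0$ that is prime to $N$. By Iwaniec's bound for Jacobsthal's function \cite{Iw}, the gaps between such $n$ are at most $J\ll\log^2N$. So the cyclic group $\langle u\rangle$ lies on the divisor $\sum_{0\leq i\leq J}(Z+iu)$. It therefore lies on a hypersurface section of degree $O(J\Delta)$ in the embedding given by $3\cL$.

Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} now gives a proper abelian subvariety $B\subset E^s$ with
\[
\deg B\cdot\ord(u\bmod B)\ll(J\Delta)^s.
\]
The implied constant depends only on $s$.

Choose a set $I$ of coordinates such that $B\to E^I$ is an isogeny, of degree $\nu\leq\deg B$, and choose $i\notin I$. On $B$ we have an identity $\nu u_i=\sum_{l\in I}\alpha_lu_l$ with $\alpha_l\in\cO$. The number $\Nr(\alpha_l)/\nu$ is the degree of the projection of $B$ to the coordinates $I\cup\{i\}\setminus\{l\}$. So $\Nr\alpha_l\leq(\deg B)^2$. Multiply the identity by the order of $u$ modulo $B$.
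\end{proof}

\begin{lem}\label{lem:sample}
Let $\varphi$ be a coset map of size at most $R$ whose image meets $U_f$. There is a torsion point $u\in\varphi^{-1}(U_f)$, of order at most $R^C$, that satisfies no relation of size at most $R$.
\end{lem}
\begin{proof}
The points to be avoided lie on a divisor of degree at most $R^C$. By induction on $s$, a divisor of degree $\Delta$ contains $O(\Delta\ell^{2s-2})$ of the $\ell^{2s}$ points of $E[\ell]^s$. Take $\ell$ to be a large power of $R$.
\end{proof}

\subsection{The Interpolation Determinant}
\begin{prop}\label{prop:det}
Let $\varphi(u)=Q+Mu$ be a coset map of size at most $\Delta$, with $s\geq1$. Let $u$ be a torsion point with $P=\varphi(u)\in U_f$, and let $N\geq3$ be divisible by the orders of $u$ and $Q$. Suppose that $f(P,T)$ has a root $y\in\K$. Then either $\varphi\circ[d!]$ is soluble, or $u$ satisfies a relation of size at most $(\Delta\eta\log N)^C$.
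\end{prop}
\begin{proof}
Put $\Lambda=\Delta\eta\log N$, and call a quantity \emph{small} if it is at most $\Lambda^C$. The equation $f(\varphi(\cdot),T)=0$ defines a finite \'etale cover of $\varphi^{-1}(U_f)$. Let $V'$ be its geometric component through $(u,y)$.

Suppose first that the normalization of $E^s$ in $V'$ is unramified along every divisor. By purity and the theorem of Serre and Lang, it is then an isogeny of degree at most $d$, so $[d!]$ factors through it. Choose $u'$ with $d!\,u'=u$. We obtain a root of $f(\varphi(d!\,\cdot),T)$ in $\Qbar(E^s)$ whose value at $u'$ is $y$. A root is determined by its value at $u'$, so this one is defined over $\K$. Thus $\varphi\circ[d!]$ is soluble.

From now on, assume that $V'$ ramifies along some divisor of $E^s$.

\smallskip
\emph{Step 1: the prime.} Let $L=H(u,Q,y)$, an abelian extension of $kK$. Let $\mathcal{A}$ be the set consisting of $a_4$, $a_6$, the coefficients of $f$, and the reciprocals of $4a_4^3+27a_6^2$ and of $\disc f(P,T)$. These numbers lie in $H(P)$ and have height $O(\eta)$. Call a prime of $L$ \emph{bad} if some element of $\mathcal{A}$ is not integral at it.

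Consider a prime $\fp$ of $kK$ that does not divide $6NN_0D\disc(k)$. It is unramified in $H(u,Q)$ by (CM1). If at least a quarter of the primes of $L$ above $\fp$ are bad, then $\fp$ contributes $\gg1$ to the sum of the heights of $\mathcal{A}$. So there are only $O(\eta)$ such $\fp$.

By Lemma \ref{lem:primes}, we can choose a prime $\fp\nmid6NN_0D\disc(k)$ of $kK$, above a small prime $p$, such that:
\begin{itemize}
\item the Frobenius of $\fp$ over $\Q$ is $c$;
\item $p>C_0\Delta$, for a large constant $C_0>d$;
\item fewer than a quarter of the primes of $L$ above $\fp$ are bad.
\end{itemize}
At a prime that is not bad, $y$ is a simple root of the reduction of $f(P,T)$. Since $L/kK$ is abelian, it follows that $\fp$ is unramified in $L$.

Let $\sigma\in\Gal(L/kK)$ be the Frobenius of $\fp$. By (CM3), $\sigma$ fixes $H$ and acts as $-p$ on $u$ and $Q$. Put
\[
y_i=\sigma^iy,\qquad\varphi_i=(-p)^i\varphi.
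\]
Then $\varphi_i(u)=\sigma^iP$ lies in $U_f$, and $y_i$ is a root of $f(\varphi_i(u),T)$.

\smallskip
\emph{Step 2: independent functions.} Fix $\kappa$ with $2^\kappa\geq4d\cdot3^r$. The equations $f(\varphi_i(\cdot),T_i)=0$, for $0\leq i\leq\kappa$, define a finite \'etale cover of a neighbourhood of $u$. Let $\mathcal{Y}$ be its geometric component through $(u,y_0,\dots,y_\kappa)$.

On $\mathcal{Y}$, the function $T_i$ generates the function field of the pull-back by $[(-p)^i]$ of a Galois conjugate of $V'$. This pull-back is irreducible because $p>d$. It therefore ramifies along a reduced divisor of degree at least $p^{2i}$. The functions $T_0,\dots,T_{i-1}$ ramify only along a divisor of degree $O(\Delta p^{2i-2})$. As $C_0$ is large,
\[
T_i\notin\Qbar(E^s)(T_0,\dots,T_{i-1})\qquad(1\leq i\leq\kappa).
\]

Let $C_1,C_2$ be large constants, to be fixed in Steps 4 and 5. Put $b=\lceil C_1t\eta\rceil$, where $t$ is the least positive integer with $4^t\geq(b\Lambda)^{C_2}$. Then $4^t$ is small. If $2^lu_i=0$ for some $i$ and some $l<t$, we have found the required relation. Otherwise the $n=2^\kappa4^{ts}$ monomials
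\begin{equation}\label{eq:monomials}
\prod_{i=1}^s\prod_{l=0}^{t-1}\xi(2^lu_i)^{a_{il}}\cdot\prod_{i=1}^\kappa T_i^{e_i},\qquad0\leq a_{il}\leq3,\quad e_i\in\{0,1\},
\end{equation}
are regular on $\mathcal{Y}$ above $u$. They are linearly independent on $\mathcal{Y}$. This follows from the previous paragraph and from the fact that $\xi$ has degree $4$ over $\Qbar(\xi\circ[2])$.

\smallskip
\emph{Step 3: a linear dependence gives a relation.} Suppose that the values of \eqref{eq:monomials} at $(u,y_0,\dots,y_\kappa)$ are linearly dependent over $H(Q)$. We obtain a non-zero function on $\mathcal{Y}$ that vanishes at this point.

Its norm to $E^s$ is regular at $u$ and vanishes there. Since $f$ is monic, the norm has a polar divisor of small degree, and hence a zero divisor of small degree. This zero divisor is defined over an extension of $H(Q)$ of degree at most $d^{\kappa+1}$, and $[H(Q):K(\tau)]\ll\Delta^2$. Apply Lemma \ref{lem:zero} to the sum of its conjugates over $K(\tau)$. This gives the required relation.

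It remains to show that the values cannot be linearly independent. Suppose that they are. Then there are $n$ elements $\nu\in\Gal(L/H(Q))$ such that the $n\times n$ matrix of conjugate values has a determinant $\mathsf{D}\neq0$. Its rows are indexed by the $\nu$.

\smallskip
\emph{Step 4: the determinant is highly divisible.} Say that the row $\nu$ is \emph{good} at a prime $\fP\mid\fp$ of $L$ if $\nu^{-1}\fP$ is not bad. Each row is good at more than three quarters of these primes. So for at least half of the primes, at least half of the rows are good. Fix such a prime $\fP$, and let $\mathcal{R}$ be its local ring.

The Weierstrass equation defines an elliptic curve over $\mathcal{R}$, and $f$ has coefficients in $\mathcal{R}$. Non-zero torsion points of order prime to $p$ have coordinates in $\mathcal{R}$. So the entries of a good row lie in $\mathcal{R}$.

Let $\nu$ be good. Since $\sigma$ fixes $\fP$, every polynomial $f(\varphi_i(\nu u),T)$ has unit discriminant. Since $\sigma$ commutes with $\nu$, its root $\nu y_i$ satisfies
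\[
\nu y_i=\sigma^i\nu y\equiv(\nu y)^{p^{2i}}\bmod p\mathcal{R}.
\]
Apply $\lceil\log_2b\rceil$ steps of Newton's method to $f(\varphi_i(\cdot),T)$, starting from $T_0^{p^{2i}}$. The result is a quotient $A_i/B_i$ of polynomials over $\mathcal{R}$ in $T_0$ and the coordinates of $\varphi_i$. These polynomials have degree at most $(b\Lambda)^C$ and do not depend on $\nu$. On every good row, $B_i$ is a unit and $\nu y_i\equiv A_i/B_i\bmod p^b$.

Multiply each good row by the unit $\prod_iB_i$, and reduce the powers of $T_0$ using $f(\varphi(\cdot),T_0)=0$. Modulo $p^b$, each column then consists, on the good rows, of the values at $(\nu u,\nu y)$ of a single expression
\[
\sum_{0\leq e<d}F_eT_0^e,\qquad F_e\in H^0(E^s_{\mathcal{R}},\cO(\mathcal{Z})).
\]
Here
\[
\mathcal{Z}=6\sum_{i=1}^s\sum_{l=0}^{t-1}\{2^lu_i=0\}+\mathcal{Z}',
\]
and $\mathcal{Z}'$ is a sum of pull-backs of the zero section under the coordinates of the $\varphi_i$, of total degree at most $(b\Lambda)^C$. The sections $\nu u$ do not meet $\mathcal{Z}$.

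The first part of $\mathcal{Z}$ is numerically equivalent to $2(4^t-1)\cL$. Fix $C_2$ so large that $3\cdot4^t\cL-\mathcal{Z}$ is ample. This choice does not depend on $C_1$. By Riemann-Roch, the free module $H^0(E^s_{\mathcal{R}},\cO(\mathcal{Z}))$ has rank at most $(3\cdot4^t)^s$.

The submatrix of good rows is therefore congruent modulo $p^b$ to a matrix over $\mathcal{R}$ of rank at most
\[
d(3\cdot4^t)^s\leq n/4.
\]
It has at least $n/2$ rows, so all its maximal minors are divisible by $p^{bn/4}$.

\smallskip
\emph{Step 5: the product formula.} For a place $w$ of $L$, let $\mu_{\nu,w}\geq1$ be the largest absolute value of an entry in the row $\nu$. Give $w$ the weight $[L_w:\Q_w]/[L:\Q]$. The entries of a row are monomials of bounded partial degrees in $st+\kappa$ numbers of height $O(\eta)$. So for each $\nu$, the weighted sum of the $\log\mu_{\nu,w}$ is $O(t\eta)$.

At every place we have $|\mathsf{D}|_w\leq\prod_\nu\mu_{\nu,w}$, with an extra factor $n!$ if $w$ is archimedean. At the primes considered in Step 4, Laplace expansion along the good rows improves this by a factor $p^{-bn/4}$. Those primes have total weight at least $1/[kK:\Q]$. The product formula gives
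\[
\frac{bn\log p}{4[kK:\Q]}\leq\log n!+O(nt\eta)=O(nt\eta).
\]
The implied constant does not depend on $C_1$. Since $b\geq C_1t\eta$, this is a contradiction when $C_1$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fibre}}
We first prove the weaker bound $(\eta\log3N)^C$ for the size, where $N$ is the order of $P$.

Start with $\varphi=\mathrm{id}$ and $u=P$, and apply Proposition \ref{prop:det}. If it gives a soluble map, we stop. Otherwise $u$ satisfies a relation $\sum\alpha_iu_i=0$, say with $a=\Nr\alpha_s\neq0$. Choose $w_i$ with $aw_i=u_i$ for $i<s$. Then
\[
u=\Bigl(aw_1,\dots,aw_{s-1},\;Q'-\bar\alpha_s\sum_{i<s}\alpha_iw_i\Bigr)\qquad\text{with }aQ'=0.
\]
So $u$ is the image of $w$ under a coset map $E^{s-1}\to E^s$ whose size is polynomial in that of the relation. Compose $\varphi$ with this map and repeat. The process stops after at most $r$ steps, because when $s=0$ the constant map $P$ is soluble. This proves the weaker bound.

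To remove the dependence on $N$, consider all soluble coset maps whose image contains $P$. Among them choose $\varphi(u)=Q+Mu$ with $s$ maximal and, subject to this, with size $\Delta$ minimal. Let $u'$ be given by Lemma \ref{lem:sample} with $R=\Delta^{C_3}$, for a large constant $C_3$. The point $P'=\varphi(u')$ has order at most $\Delta^C$, and $f(P',T)$ has a root in $\K$. By the weaker bound, $P'$ lies in the image of a soluble map $\varphi'(w)=Q'+M'w$ of size $\Delta'\leq(\eta\log3\Delta)^C$.

Suppose that $\Delta'<\Delta$. By Cramer's rule, the row vectors $\lambda$ with $\lambda M'=0$ are spanned over $K$ by vectors over $\cO$ whose entries have norm $O(\Delta^r)$. For each of these,
\[
\ord(Q)\ord(Q')\,\lambda Mu'=0.
\]
The choice of $u'$ forces $\lambda M=0$. So the image of $M$ lies in that of $M'$. Since the images of $\varphi$ and $\varphi'$ share the point $P'$, the first is contained in the second. This contradicts the choice of $\varphi$.

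Hence $\Delta\leq(\eta\log3\Delta)^C$, and so $\Delta\leq\eta^C$. \qed

\begin{cor}\label{cor:fixed}
Fix $\tau$, and consider a $\Gamma$-torsor over a dense open subset of $E^r$, defined over $H$, with $\Gamma$ finite. Assume that it remains geometrically connected after pull-back by every $[n]$. Then $\rho_P(G_\K)=\Gamma$ for all torsion points $P$ outside a proper closed subset.
\end{cor}
\begin{proof}
For each proper subgroup of $\Gamma$, describe the corresponding quotient of the torsor birationally by a polynomial $f$ as above. Every coset map with $s=r$ is dominated by some $[n]$, so none of these is soluble. There are only finitely many coset maps with $s<r$ and size at most $\eta^C$. Apply Theorem \ref{thm:fibre}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
We prove Theorem \ref{thm:galois} for $r\geq1$. Say that a torsion point $P=(P_1,\dots,P_r)$ is \emph{$B$-generic} if $\sum\lambda_iP_i\neq0$ for all non-zero $\lambda\in\Z^r$ with $\max|\lambda_i|\leq B$. After shrinking $U$, it suffices to show the following. If $B$ is a large constant, then $\rho_x(G_\K)=G$ for every special point $x=(\tau,P)\in U$ with $P$ $B$-generic and $|D|$ large. Indeed, the excluded special points lie on finitely many divisors.

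\subsection{Density of Torsion Curves}
\begin{lem}\label{lem:dense}
Let $\Omega\subset(\R/\Z)^{2\times r}$ be a non-empty open set. If $B$ is large, then the $\Gamma(N_0)$-orbit of every $B$-generic point $P\in(\Q/\Z)^{2\times r}$ meets $\Omega$.
\end{lem}
\begin{proof}
We check Weyl's criterion. Fix a non-zero matrix $\Theta\in\Z^{r\times2}$, and average $\exp(2\pi i\Tr(\gamma P\Theta))$ over $\gamma\in\Gamma(N_0)$. By symmetry we may assume that the first column of $\Theta$ is non-zero. The first column $w$ of $P\Theta$ then has order $n$, where $n\to\infty$ as $B\to\infty$.

Multiplying $\gamma$ on the left by $\left(\begin{smallmatrix}1&N_0\\0&1\end{smallmatrix}\right)$ adds $N_0(\gamma w)_2$ to the trace. So the average is bounded by the proportion of $\gamma$ with $N_0(\gamma w)_2=0$. The orbit of $w$ has $\gg_{N_0}n^2$ elements, and at most $N_0n$ of them satisfy this condition. Hence the average tends to zero.
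\end{proof}

\subsection{The Monodromy of a Fibre}
Consider the geometric generic fibre of $W(N_0)\to Y(N_0)$. Pull the torsor on this fibre back by $[n]$. Its monodromy group is a normal subgroup of $G$, and it decreases as $n$ becomes more divisible. After raising the level, we may assume that it does not depend on $n$. Call it $G_1$.

Over a smaller $U$, the quotient $V/G_1$ is the pull-back of an admissible torsor over an open subset of $Y(N_0)$. So Proposition \ref{prop:curve} gives
\begin{equation}\label{eq:base}
\rho_x(G_\K)G_1=G
\end{equation}
for all special points $x\in U$ with $|D|$ large.

Fix a Weierstrass equation for the generic elliptic curve. For each proper subgroup $G'<G$, describe $V/G'$ by a polynomial $f_{G'}\in k(Y(N_0))[\xi_i,\upsilon_i][T]$ that is monic in $T$. Shrink $U$ to a principal open set in these coordinates on which all the discriminants are invertible. After rescaling $T$, we may assume that the fibre $U_\tau$ equals $U_{f_{G'}}$ for all $G'$ and all but finitely many $\tau$.

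\subsection{The Seed Fibre}
For all but finitely many $\tau_0$, a geometric component $V^\circ$ of $V_{\tau_0}$ is a $G_1$-torsor that remains connected after pull-back by $[|G|!]$. It then remains connected after pull-back by every $[n]$. Indeed, a common subcover of $V^\circ$ and $[n]$ is an isogeny of degree at most $|G|$, and so is a subcover of $[|G|!]$.

Fix such a CM point $\tau_0$ with real $j$-invariant, and let $E_0$ be its curve. A bar will denote complex conjugation. Enlarge $k$ so that $\tau_0$, its CM field, the component $V^\circ$ and an isomorphism $\bar E_0\simeq E_0$ are all defined over $k$.

Apply Corollary \ref{cor:fixed} to the $G_1^4$-torsor $V^\circ\times\bar V^\circ\times V^\circ\times\bar V^\circ$ over an open subset of $E_0^{4r}$. Let $Z_0$ be the exceptional set. The points $(P_0,\bar P_0,P_1,\bar P_1)$, with $P_0,P_1\in E_0^r(\C)$, are Zariski dense. So there are non-empty open sets $\Omega_0,\Omega_1\subset E_0^r(\C)$ such that
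\[
(P_0,\bar P_0,P_1,\bar P_1)\notin Z_0\qquad\text{whenever }P_0\in\Omega_0\text{ and }P_1\in\Omega_1.
\]
Identify $E_0^r(\C)$ with $(\R/\Z)^{2\times r}$, and fix $B$ so that Lemma \ref{lem:dense} applies to both $\Omega_0$ and $\Omega_1$.

\subsection{Reduction of the Torsion Order}
Suppose that $x=(\tau,P)\in U$ is special, that $P$ is $B$-generic, that $|D|$ is large, and that $G'=\rho_x(G_\K)\neq G$. Then $f_{G'}(x,T)$ has a root in $\K$.

The coefficients of the Weierstrass equation and of $f_{G'}$ at $\tau$ have height $\ll1+h(j(\tau))$. So Theorem \ref{thm:fibre} applies with $\eta=|D|^{o(1)}$. It gives a soluble coset map $\varphi(u)=Q+Mu$, of size $\Delta=|D|^{o(1)}$, whose image contains $P$.

Take $u'$ from Lemma \ref{lem:sample} with $R=(B\Delta)^{C_4}$, for a large constant $C_4$. The point $P'=\varphi(u')$ lies in $U_\tau$ and has order $|D|^{o(1)}$. It is also $B$-generic. To see this, suppose that $\lambda P'=0$ with $\max|\lambda_i|\leq B$. Then $\ord(Q)\lambda Mu'=0$, so $\lambda M=0$ by the choice of $u'$. Hence $\lambda Q=0$ and $\lambda P=0$, which forces $\lambda=0$.

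Since $\varphi$ is soluble, $f_{G'}((\tau,P'),T)$ has a root in $\K$. So the Galois image at $(\tau,P')$ is again a proper subgroup of $G$. Replacing $P$ by $P'$, we may assume that $x=\iota(\tilde x)$ for a torsion curve $\iota$ of level $N=|D|^{o(1)}$.

\subsection{Witnesses}
The points of the torsion curve above $\tau_0$ form a $\Gamma(N_0)$-orbit of $B$-generic points of $E_0^r$. So there are $\tilde x_0,\tilde x_1\in Y(N)$ with $\iota(\tilde x_i)=(\tau_0,P_i)$ and $P_i\in\Omega_i$.

Fix $g\in G_1$. By the choice of $Z_0$, there is $\varrho\in G_{k^{\ab}}$ that acts as $(g,1,1,1)$ on the fibre above $(P_0,\bar P_0,P_1,\bar P_1)$. Put $\phi=\varrho c$. It has two properties.
\begin{itemize}
\item It agrees with $c$ on $k^{\ab}$. This field contains $kK(\zeta_N)$ and the coordinates of $\tilde x_0$ and $\tilde x_1$.
\item The element $c\varrho c$ acts trivially on the fibres of $V^\circ$ above $P_0$ and $P_1$. So $\phi^2=\varrho\cdot c\varrho c$ acts on these fibres as $g$ and as $1$.
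\end{itemize}

Let $L$ be generated over $kK(\zeta_N)$ by the $N$-torsion of $E_0$ and $\bar E_0$ and by the four fibres. This field is stable under $c$ and $\varrho$, hence under $\phi$. It is generated over $kK(\zeta_N)$ by boundedly many numbers of bounded height and of degree at most $N^C$. Therefore
\[
[L:\Q]\leq N^C,\qquad\log|\disc L|\leq N^C\log|D|.
\]
The same height bound shows that the two points $\iota(\tilde x_i)$ reduce into $\mathcal{U}$ at all places above all but $N^C$ rational primes.

Lemma \ref{lem:primes} gives a prime $p\leq(N\log|D|)^C$, outside this set and not dividing $m_0ND$, and a place above it with Frobenius $\phi$ on $L$. The prime $p$ is inert in the CM field of $E_0$. So $\tilde x_1$ and $\tilde x_0$ reduce to supersingular points of $Y(N)(\F_{p^2})$, and their Frobenius classes are $1$ and $g$.

As $p=|D|^{o(1)}$, every $g\in G_1$ is witnessed. Proposition \ref{prop:transfer} and \eqref{eq:base} give $\rho_x(G_\K)=G$, a contradiction. This proves Theorem \ref{thm:galois}, and with it Theorem \ref{thm:main}. \qed

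\section{Applications}\label{sec:app}
\subsection{Abelian Values and Equidistribution}
\begin{proof}[Proof of Corollary \ref{cor:converse}]
Enlarge $k$ and choose $n$ so that $f$ splits over $k(W(n))$ into factors that are irreducible over $\cF$. Each factor defines a cover of $W(n)$ with no congruence subcover. By Theorem \ref{thm:main}, a factor of degree at least two has no root in $\K$ at special points outside a proper closed subset. So some factor is linear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
Take $k\subset\Q^{\ab}$, and enlarge $Z$ so that it is defined over $k$ and contains the branch locus. The set $Z(\C)$ is closed and has measure zero, so only finitely many $x_i$ lie in it.

For the other $i$, the group $G_\K\subset G_{\Q^{\ab}}$ is transitive on $\pi^{-1}(x_i)$. So the genus orbit of $v_i$ is the full preimage of the genus orbit of $x_i$. The average of a function in $C_c(V(\C))$ over the fibres of $\pi$ is bounded, compactly supported, and continuous outside $Z(\C)$. Apply the equidistribution in $W(\C)$ to this average.
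\end{proof}

\subsection{Open Image}
\begin{proof}[Proof of Theorem \ref{thm:open}]
We use the Frattini argument of Serre \cite[\S10.6]{Se}. After shrinking, we may assume that $V$ is finite \'etale over an open set $U\subset W$, so that $\pi_1(V)$ is open in $\pi_1(U)$. Let $\mathcal{C}\subset\mathcal{C}_k$ be the normal subgroups of $\pi_1(U)$ that fix $\cF$ and $\bigcup_nk^{\ab}(W(n))$ respectively. Then $\mathcal{C}_k/\mathcal{C}=G_{k^{\ab}}$. For a special point $x\in U$, every decomposition group $\mathcal{D}_x\simeq G_\K$ lies in $\mathcal{C}_k$.

The group $\Pi_k=\rho(\mathcal{C}_k\cap\pi_1(V))$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Choose an open normal subgroup $\mathcal{N}$ of $\pi_1(U)$, contained in $\pi_1(V)$, such that $\rho(\mathcal{N}\cap\mathcal{C}_k)$ lies in this Frattini subgroup. By Theorem \ref{thm:galois}, applied after raising the level and enlarging the field, $\mathcal{D}_x\mathcal{N}\supset\mathcal{C}$ for all special $x$ outside a proper closed subset.

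The finite group $\mathcal{C}_k/\mathcal{C}(\mathcal{N}\cap\mathcal{C}_k)$ is a quotient of the commutator subgroup of $\Gal(k_1/k)$, for some finite Galois extension $k_1/k$. Suppose that $K\subset k$ or $K\not\subset k_1$. Then $G_{kK}$ surjects onto $\Gal(k_1/k)$, so $G_\K$ surjects onto the commutator subgroup. Hence $\mathcal{D}_x(\mathcal{N}\cap\mathcal{C}_k)=\mathcal{C}_k$, and therefore
\[
\rho(\mathcal{D}_x\cap\pi_1(V))=\Pi_k.
\]
For each of the finitely many remaining fields $K$, repeat the argument with $kK$ in place of $k$. In all cases the Galois image at every point above $x$ contains $\Pi'=\rho(\mathcal{C}\cap\pi_1(V))$.

It remains to see that $\Pi'$ is open in $\Pi$. The Lie group $\Pi/\Pi'$ is a quotient of an open subgroup of $\SL_2(\hat\Z)\ltimes\hat\Z^{2r}$. The factors at primes other than $\ell$ have finite image, since their product has arbitrarily small open subgroups with no non-trivial pro-$\ell$ quotient. So the Lie algebra of $\Pi/\Pi'$ is a quotient of $\mathfrak{sl}_2(\Q_\ell)\ltimes\Q_\ell^{2r}$. Every non-zero quotient of this algebra surjects onto $\mathfrak{sl}_2(\Q_\ell)$. By hypothesis, $\Pi/\Pi'$ is finite.
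\end{proof}

\subsection{Unlikely Intersections}
\begin{proof}[Proof of Corollary \ref{cor:ZP}]
(1) We follow Andr\'e \cite[\S5]{An96}. A divisor class on $\mathcal{X}_v$ is fixed by an open subgroup of the Galois image. If $v$ lies outside the exceptional set of Theorem \ref{thm:open}, the class is fixed by a subgroup of finite index of the monodromy group. By the theorem of the fixed part and the Lefschetz $(1,1)$-theorem, a multiple of it extends over a finite cover of $V$. So the Picard number does not jump at $v$.

(2) We may assume that $S$ has neat level and adjoint group $\mathbf{G}$, and we may replace $V$ by a smooth open subset that is quasi-finite over $W^r$. The tower of level structures at $\ell$ gives $\rho\colon\pi_1(V)\to\mathbf{G}(\Q_\ell)$.

By \cite{An92}, the connected algebraic monodromy group is a normal factor $\mathbf{G}_1$ of $\mathbf{G}=\mathbf{G}_1\times\mathbf{G}_2$. The projection of $V$ to the Shimura variety of $\mathbf{G}_2$ is then a single Hodge generic point. The Lie algebra of $\Pi$ is an ideal of $\mathrm{Lie}(\mathbf{G}_1)\otimes\Q_\ell$ with non-zero projection to each simple factor, so it is the whole algebra. Hence Theorem \ref{thm:open} applies. At special points $(x,s)$ outside a proper closed subset, the Galois image contains an open subgroup of $\mathbf{G}_1(\Q_\ell)$.

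On the other hand, by the functoriality of canonical models, an open subgroup of the Galois image is conjugate into the $\Q_\ell$-points of the Mumford-Tate group of $s$, see \cite[\S2]{UY}. This Mumford-Tate group therefore contains $\mathbf{G}_1$. It also surjects onto $\mathbf{G}_2$, so it equals $\mathbf{G}$. Thus $s$ lies on no proper special subvariety.
\end{proof}

\end{document}
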